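\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mn}{\mathsf{n}}
\newcommand{\mw}{\mathsf{w}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{The fourth moment of Hecke $L$-functions over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

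\begin{abstract}
In this paper, we evaluate the fourth moment of the central values of Hecke $L$-functions of prime conductor over an arbitrary number field, with a power-saving error term. We do the same for the second moment of the character twists of cuspidal $L$-functions on $\mathrm{GL}_{2}$. This extends theorems of Young and of Kowalski, Michel, and Sawin from $\mb{Q}$ to all number fields. The results are unconditional, and the exponent saved is independent of the field. The proof combines period integrals, lattice-point counting, and expansion in $\PSL_{2}(\Fq)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}

We fix a number field $F$ of degree $n$, with ring of integers $\mc{O}$ and adele ring $\A$, and we let $\kappa$ be the residue of $\zeta_{F}$ at $1$. The letter $\p$ stands for a prime ideal of norm $q$, and $\Fq:=\mc{O}/\p$. For $x\in F_{\infty}:=F\otimes\mb{R}$, we let $\|x\|$ be the largest modulus of its real and complex coordinates. An idele $y$ has archimedean part $y_{\infty}$, finite part $y_{f}$, and module $|y|$. For $t>0$, we set $t^{\sharp}:=\max\{t,1/t\}$, and we let $\iota(t)$ be the idele equal to $t^{1/n}$ at the archimedean places and to $1$ elsewhere, so that $|\iota(t)|=t$.

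We write $\A^{1}$ and $F_{\infty}^{1}$ for the subgroups of $\A^{\times}$ and $F_{\infty}^{\times}$ of module $1$. The Haar measure $dy$ on $\A^{1}$ gives volume $1$ to $C^{1}:=F^{\times}\backslash\A^{1}$, and $\A^{\times}=\A^{1}\times\iota(\mb{R}_{>0})$ carries the measure $dy\,dt/t$. Giving volume $1$ to each $\mc{O}_{v}^{\times}$, we obtain measures $du$ on $F_{\infty}^{1}$ and $du\,dt/t$ on $F_{\infty}^{\times}$. All $L$-functions are taken without archimedean factors. Implied constants may depend on $F$, on the fixed representations and test functions, and on exponents such as $\varepsilon,\eta,\sigma,B$, but never on $\p$.

\subsection{Background and Main Results}

The fourth moment is the highest moment of central values of Dirichlet $L$-functions to a single modulus that has been evaluated asymptotically. Heath-Brown \cite{HB} found its leading term. Thirty years later, Young \cite{Young} proved the following.

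\begin{theorem}[Young]
\label{thm:Young}
There is a polynomial $P$ of degree $4$ such that, for all odd primes $q$,
$$\sum_{\substack{\chi\bmod q\\ \chi\neq\chi_{0}}}|L(1/2,\chi)|^{4}=qP(\log q)+O\left(q^{1-5/512+\varepsilon}\right).$$
\end{theorem}

Since $L(s,\chi)^{2}$ is the twisted $L$-function of an Eisenstein series, one may ask the same question for $L(1/2,f\otimes\chi)\overline{L(1/2,g\otimes\chi)}$, with $f$ and $g$ fixed modular forms. For prime moduli, Blomer, Fouvry, Kowalski, Michel, and Mili\'cevi\'c \cite{BFKMM} obtained a power saving when at most one of the forms is cuspidal, and Kowalski, Michel, and Sawin \cite{KMS} settled the case of two cusp forms. Composite moduli are treated in \cite{BM}, \cite{XWu}, \cite{MQW}, \cite{Pascadi}, and \cite{BP}.

All of these results concern the field $\mb{Q}$. Over other number fields, fourth moments of Hecke $L$-functions have been studied by Sarnak \cite{Sarnak}, Michel and Venkatesh \cite[Section 4.5]{MV}, Nelson \cite{Nelson}, and Wu \cite{HWu}. Their moments include an integration along the critical line. This integration suppresses the unbalanced shifted convolution sums, which are the main obstacle in \cite{Young} and \cite{KMS}. To our knowledge, a power-saving formula at the central point, for a single conductor, was not known for any field $F\neq\mb{Q}$, in either the Eisenstein or the cuspidal case. We prove such a formula for every $F$ and in both cases.

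By a Hecke character we mean a unitary character of $F^{\times}\backslash\A^{\times}$ that is trivial on $\iota(\mb{R}_{>0})$. Let $\mc{X}(\p)$ be the set of Hecke characters of conductor exactly $\p$. This set is infinite when $F\neq\mb{Q}$. On the other hand, when $F$ has infinitely many units, it may contain no character of finite order. We therefore weight characters by their archimedean component: for $k\in C_{c}^{\infty}(F_{\infty}^{1})$ we put
$$\hat{k}(\chi):=\int_{F_{\infty}^{1}}k(u)\chi(u)\,du.$$
By Poisson summation, the sum of $\hat{k}(\chi)$ over the characters of conductor dividing $\p$ is $q-1$ times the sum of $k$ over the units congruent to $1$ modulo $\p$. Hence, the weighted size of the family is
$$\sum_{\chi\in\mc{X}(\p)}\hat{k}(\chi)=k(1)q+O(1).$$

\begin{theorem}
\label{thm:fourth}
There is an absolute constant $\delta>0$ with the following property. For every number field $F$ and every $k\in C_{c}^{\infty}(F_{\infty}^{1})$ there is a polynomial $P$ of degree at most $4$ such that
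$$\sum_{\chi\in\mc{X}(\p)}\hat{k}(\chi)|L(1/2,\chi)|^{4}=qP(\log q)+O\left(q^{1-\delta}\right)$$
for all prime ideals $\p$. The coefficient of $X^{4}$ in $P(X)$ is $k(1)\kappa^{4}/(12\zeta_{F}(2))$.
\end{theorem}

If $F$ is imaginary quadratic, we may take $k$ constant. We then obtain the unweighted fourth moment over the primitive ray class characters modulo $\p$. For $F=\mb{Q}$, the leading constant is Heath-Brown's $1/(2\pi^{2})$.

Theorem \ref{thm:fourth} is a special case of a statement on $\mathrm{GL}_{2}$. Let $\pi_{1}$ and $\pi_{2}$ be automorphic representations of $\mathrm{GL}_{2}(\A)$ with the same unitary central character $\omega$. We assume that each of them is either cuspidal, of arbitrary level and archimedean type, or the Eisenstein representation $1\boxplus1$, whose $L$-function is $\zeta_{F}(s)^{2}$. We write $L(s,\pi_{i})=\sum_{\mf{a}}\lambda_{i}(\mf{a})\Nm\mf{a}^{-s}$ and
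$$\mc{D}(s):=\sum_{\mf{a}}\frac{\lambda_{1}(\mf{a})\overline{\lambda_{2}(\mf{a})}}{\Nm\mf{a}^{s}},\qquad
d:=\begin{cases}4&\text{if }\pi_{1}=\pi_{2}=1\boxplus1,\\1&\text{if }\pi_{1}\cong\pi_{2}\text{ is cuspidal},\\0&\text{otherwise.}\end{cases}$$
Then $d$ is the order of the pole of $\mc{D}$ at $1$, and we set $c:=\lim_{s\to1}(s-1)^{d}\mc{D}(s)$. For $\p$ prime to the conductors of $\pi_{1}$ and $\pi_{2}$, let
$$\mc{M}(\p):=\sum_{\chi\in\mc{X}(\p)}\hat{k}(\chi)L(1/2,\pi_{1}\otimes\chi)\overline{L(1/2,\pi_{2}\otimes\chi)}.$$
We say that $\pi_{1}$ and $\pi_{2}$ are \emph{of the same type} if $\pi_{1,v}\cong\pi_{2,v}$ at every archimedean place and at every place where one of them ramifies.

\begin{theorem}
\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. For all $F$, $\pi_{1}$, $\pi_{2}$, and $k$ as above there is a polynomial $P$ of degree at most $d$ such that
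$$\mc{M}(\p)=qP(\log q)+O\left(q^{1-\delta}\right).$$
If $\pi_{1}$ and $\pi_{2}$ are of the same type, and in particular if they are equal, the coefficient of $X^{d}$ in $P(X)$ is $2ck(1)/d!$.
\end{theorem}

No condition is imposed on the residue degree or the ideal class of $\p$, and the Ramanujan Conjecture is not assumed. The value of $\delta$ given by the proof is very small, so for $F=\mb{Q}$ the papers cited above have much better exponents. We do not compute the lower coefficients of $P$.

\subsection{General Description of Methods}

We first prove the asymptotic formula with a polynomial that depends on a cut-off parameter.

\begin{prop}
\label{prop:cutoff}
There is an absolute constant $\delta_{0}>0$ such that, in the setting of Theorem \ref{thm:main}, there exist polynomials $P_{Y}$ ($Y\geq2$) of degree at most $d$, independent of $\p$, with
$$\mc{M}(\p)=qP_{Y}(\log q)+O\left(q^{1-\delta_{0}}\right)$$
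for large $q$, uniformly in $q^{1/1000}\leq Y\leq q^{1/100}$. If $\pi_{1}$ and $\pi_{2}$ are of the same type and $Y$ is large, the coefficient of $X^{d}$ in $P_{Y}(X)$ is $2ck(1)/d!$.
\end{prop}

Comparing this formula at different primes shows that the polynomials $P_{Y}$ converge rapidly. This gives Theorem \ref{thm:main} (Section \ref{sec:final}), without any evaluation of off-diagonal main terms.

To prove Proposition \ref{prop:cutoff}, we write the twisted $L$-values as periods along a unipotent translate of the diagonal torus, as in Venkatesh \cite{Venkatesh}. Then $\mc{M}(\p)$ becomes the integral of a correlation $I(t_{1},t_{2})$ over $t_{1},t_{2}>0$. Over $\mb{Q}$, this is the covariance of $f((a+it_{1})/q)$ and $g((a+it_{2})/q)$ as $a$ varies modulo $q$. Like Young \cite{Young}, we distinguish a balanced and an unbalanced range, and we divide the former in two.

If $t_{1}$ and $t_{2}$ are comparable, and both large or both small, a lattice-point count isolates a diagonal term. If both are close to $1$, then $I(t_{1},t_{2})$ is essentially a Hecke operator applied to a product of two automorphic forms, and the spectral gap applies. In the Eisenstein case the growth of this product has to be subtracted first, an idea that goes back to Zagier \cite{Zagier} (see also \cite[Section 4.3]{MV}).

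The difficult part of the unbalanced range is where $t_{1}$ is large and $t_{2}$ is small. There we must show that a function on $\Fq$ with small frequencies is almost orthogonal to the composition of another such function with $e\mapsto1/e$.

\begin{prop}
\label{prop:bilinear}
For every $\eta\in(0,1)$ there is $\delta(\eta)>0$, depending only on $\eta$, such that the following holds. Let $\mc{B}$ be the image in $\Fq$ of the box $\{x\in\mc{O}:\|x\|^{n}\leq q^{1-\eta}\}$, let $\psi_{q}$ be a non-trivial additive character of $\Fq$, and let $c_{1},c_{2}\in\Fq^{\times}$. For $i=1,2$ let $f_{i}$ be a linear combination of the functions $e\mapsto\psi_{q}(c_{i}xe)$ on $\Fq$, with $x\in\mc{B}\setminus\{0\}$. Then
$$\sum_{e\in\Fq^{\times}}f_{1}(e)\overline{f_{2}(1/e)}\ll q^{-\delta(\eta)}\|f_{1}\|_{\ell^{2}}\|f_{2}\|_{\ell^{2}}.$$
\end{prop}

This is a bound for bilinear forms in Kloosterman sums. For $F=\mb{Q}$ it is due to Shkredov \cite[Theorem 4]{Shkredov}, who built on Bourgain \cite{Bourgain}, and Pascadi \cite{Pascadi} has remarked that Shkredov's bound can stand in for the one in \cite{KMS}. We follow the route of Bourgain and Shkredov through the Bourgain--Gamburd method \cite{BG}. The additional difficulty here comes from the subfields of $\Fq$. We handle them by a counting argument whose exponent does not depend on $n$.

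\section{Proof of Proposition \ref{prop:cutoff}}

By a theorem of Dixmier and Malliavin \cite{DM}, every element of $C_{c}^{\infty}(F_{\infty}^{1})$ is a finite sum of convolutions of two such elements. By linearity, we may therefore assume that
\begin{equation}
\label{eq:k}
\hat{k}=\hat{k}_{1}\overline{\hat{k}_{2}},\qquad k(1)=\int_{F_{\infty}^{1}}k_{1}\overline{k_{2}}\,du,
\end{equation}
with $k_{1},k_{2}\in C_{c}^{\infty}(F_{\infty}^{1})$. From now on, $q$ is large in terms of the fixed data.

\subsection{Preliminaries}

Let $G:=\mathrm{GL}_{2}$, let $\mathrm{B}$ be its upper triangular subgroup, and let
$$\ma(y):=\sm{y}{0}{0}{1},\qquad\mn(x):=\sm{1}{x}{0}{1},\qquad\mw:=\sm{0}{1}{1}{0}\in G(F).$$
For $x\in\A^{2}$ we put $\|x\|_{\A}:=\prod_{v}\|x_{v}\|_{v}$. Here $\|\cdot\|_{v}$ is the maximum norm at finite places, the Euclidean norm at real places, and its square at complex places. For $g\in G(\A)$ we set
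$$H(g):=|\det g|\cdot\|(0,1)g\|_{\A}^{-2},\qquad\Ht(g):=\max_{\gamma\in \mathrm{B}(F)\backslash G(F)}H(\gamma g).$$
Reduction theory gives $\Ht(g)\gg1$. Hadamard's inequality and the product formula give
\begin{equation}
\label{eq:twocusps}
H(\gamma g)H(\gamma'g)\leq1\qquad\text{if }\mathrm{B}(F)\gamma\neq \mathrm{B}(F)\gamma'.
\end{equation}
In particular, $\Ht(\ma(y))\leq|y|^{\sharp}$.

Whittaker functions are taken with respect to the standard character $\psi$ of $F\backslash\A$, and we abbreviate $W(\ma(z))$ to $W(z)$. Let $\partial$ be a finite idele generating the different. Let $\mc{S}$ consist of the archimedean places and of the primes dividing the different or the conductor of $\pi_{1}$ or $\pi_{2}$. We use the following standard facts on $\pi\in\{\pi_{1},\pi_{2}\}$ and its coefficients $\lambda$. General references are \cite{JL}, \cite{Jacquet}, and \cite[Sections 3.2 and 4.1]{MV}.

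\begin{itemize}
\item[(F1)] By Blomer and Brumley \cite{BB}, $7/64$ is an admissible exponent towards the Ramanujan Conjecture on $\mathrm{GL}_{2}$, at all places. Thus $|\lambda(\p^{j})|\leq(j+1)q^{7j/64}$. Every smooth Whittaker function of $\pi_{\infty}$ satisfies $W_{\infty}(z)\ll|z|^{3/8}(1+\|z\|)^{-B}$ for all $B$. At a finite place, $W_{v}(z)\ll|z|_{v}^{3/8}$, and $W_{v}(z)=0$ for large $|z|_{v}$.\vspace{1mm}

\item[(F2)] The series $\sum_{\mf{a}}|\lambda(\mf{a})|^{j}\Nm\mf{a}^{-1-\sigma}$ converges for $j=2,4$ and $\sigma>0$. This follows from (F1) and Rankin--Selberg theory for $\pi$ and its adjoint lift \cite{GJ}. The part of $\mc{D}(s)$ prime to $\mc{S}$ is $L^{\mc{S}}(s,\pi_{1}\times\tilde{\pi}_{2})/\zeta_{F}^{\mc{S}}(2s)$. After multiplication by $(s-1)^{d}$, it is holomorphic and of polynomial growth in $3/4\leq\Re s\leq2$ (see also \cite{GS}).\vspace{1mm}

\item[(F3)] Every function in $C_{c}^{\infty}(F_{\infty}^{\times})$ has the form $z\mapsto W_{\infty}(z)$ for a smooth Whittaker function of $\pi_{\infty}$. On each local Whittaker model, the pairing $\int W(z)\overline{W'(z)}\,d^{\times}z$ is invariant under the whole local group. The finite part of the newvector can be normalised so that $W_{f}(z)=\lambda(\mf{a})\Nm\mf{a}^{-1/2}$, where $\mf{a}$ is the ideal generated by $\partial z$ and $\lambda$ vanishes on non-integral ideals.\vspace{1mm}

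\item[(F4)] A smooth form $\varphi\in\pi$ with Whittaker function $W$ has the expansion
$$\varphi(g)=\varphi_{N}(g)+\sum_{\xi\in F^{\times}}W(\ma(\xi)g),$$
where $\varphi_{N}$ is its constant term. If $\pi$ is cuspidal, then $\varphi_{N}=0$. If $\pi=1\boxplus1$ and $\varphi$ is spherical at the finite places, then $\varphi_{N}=H^{1/2}(b+b'\log H)$, where $b(g)$ and $b'(g)$ are smooth functions of the point $(0:1)g_{\infty}\in\mb{P}^{1}(F_{\infty})$. In both cases $\varphi\ll\Ht^{2/3}$ and $\varphi_{N}\ll1+H$ everywhere, and $\varphi-\varphi_{N}\ll1/H$ where $H\geq1$.
\end{itemize}

Fix $\vartheta\in C_{c}^{\infty}(\mb{R}_{>0})$ with $\int\vartheta(t)\,dt/t=1$. Let $\varphi_{i}\in\pi_{i}$ be the form whose Whittaker function $W_{i}$ is the normalised newvector at the finite places and satisfies
$$W_{i,\infty}(u\iota(t))=k_{i}(u)\vartheta(t)\qquad(u\in F_{\infty}^{1},\ t>0).$$
We also put $\varphi_{i}^{*}(g):=\varphi_{i}(g\mw)$. Below, $\varphi$ is any one of $\varphi_{1},\varphi_{2},\varphi_{1}^{*},\varphi_{2}^{*}$, and every object attached to $\varphi$ inherits its index and its star.

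By (F1) and (F3), there is a fixed integer $D\geq1$ such that $W(z)=0$ unless $Dz_{f}$ is integral. For $z\in\A^{\times}$ we set
$$\langle z\rangle:=1+\|z_{\infty}\|,\qquad\Lambda(z):=\{\xi\in F:D\xi z_{f}\text{ is integral}\}.$$
For $\xi\in\Lambda(z)$, let $[\xi z]\in\Fq$ be the residue of $\xi z_{\p}$. For $x\in\Fq$ and a fixed $B\geq0$, we define
$$\alpha_{z}(x):=\sum_{[\xi z]=x}W(\xi z),\qquad\alpha_{z}^{+}(x):=\sum_{[\xi z]=x}|W(\xi z)|\langle\xi z\rangle^{B}.$$
Here and below, $\xi$ ranges over $\Lambda(z)\setminus\{0\}$. We denote by $\mb{E}_{M}$ the mean over the idele classes $z$ with $|z|=1/M$.

\begin{lem}
\label{lem:means}
For $M>0$, $\sigma>0$, and $j\in\{2,4\}$, we have
\begin{itemize}
\item[$i)$] $\mb{E}_{M}\left(\sum_{x}\alpha_{z}^{+}(x)\right)^{2}\ll M^{1+\sigma}$;\vspace{1mm}
\item[$ii)$] $\mb{E}_{M}\sum_{x}\alpha_{z}^{+}(x)^{j}\ll(1+M/q)^{j-1}M^{1-j/2+\sigma}$;\vspace{1mm}
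\item[$iii)$] $\mb{E}_{M}\sum_{[\xi z]=0}|W(\xi z)|^{2}\ll q^{-1/2}M^{\sigma}$.
\end{itemize}
\end{lem}

\begin{proof}
For $|z|=1/M$ and $\xi\in\Lambda(z)\setminus\{0\}$, the product formula gives
\begin{equation}
\label{eq:minimum}
\|\xi z_{\infty}\|^{n}\geq\frac{|z|}{|\xi z_{f}|}\gg\begin{cases}1/M&\text{always},\\q/M&\text{if }[\xi z]=0.\end{cases}
\end{equation}
The sum of $(1+\|x\|)^{-2n}$ over a $\rho$-separated subset of $F_{\infty}$ is $O(1+\rho^{-n})$, and it is $O(\rho^{-n})$ if all its points satisfy $\|x\|\geq\rho$. Applying (\ref{eq:minimum}) to lattice points and their differences, we find that
\begin{equation}
\label{eq:count}
\sum_{\xi}\langle\xi z\rangle^{-2n}\ll M,\qquad\sum_{[\xi z]=x}\langle\xi z\rangle^{-2n}\ll1+M/q.
\end{equation}

Next, we claim that for every $B'\geq0$
\begin{equation}
\label{eq:RS}
\mb{E}_{M}\sum_{\xi}|W(\xi z)|^{j}\langle\xi z\rangle^{B'}\ll M^{s},\qquad\text{where }s:=1-j/2+\sigma.
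\end{equation}
By (F1), $|W(z)|^{j}\langle z\rangle^{B'}\ll\mc{W}(z):=|W_{f}(z_{f})|^{j}|z_{\infty}|^{3j/8}\langle z\rangle^{-B''}$, with $B''$ as large as we please. Moreover, $\mc{W}(\iota(t)z)\asymp\mc{W}(z)$ for $1\leq t\leq2$. After unfolding, the left-hand side of (\ref{eq:RS}) is thus
$$\ll M^{s}\int_{\A^{\times}}\mc{W}(z)|z|^{s}\,d^{\times}z.$$
The factors of this integral at $\mc{S}$ converge because $3j/8+s>0$, and the product of the others converges by (F2). This proves (\ref{eq:RS}).

Parts $i)$ and $ii)$ follow from (\ref{eq:count}), (\ref{eq:RS}), and H\"older's inequality. For part $iii)$ we repeat the proof of (\ref{eq:RS}) with $j=2$. The factor at $\p$ is now at most $\sum_{l\geq1}|\lambda(\p^{l})|^{2}q^{-l}\ll q^{-1/2}$.
\end{proof}

\subsection{The Moment as a Period}

Let $\varpi$ be a uniformiser of $F_{\p}$, regarded as an idele, and let $\mm:=\sm{\varpi}{1}{0}{1}\in G(F_{\p})$. We define $f(y):=\varphi(\ma(y)\mm)$ for $y\in F^{\times}\backslash\A^{\times}$. For $e\in\mc{O}_{\p}^{\times}$ we have
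\begin{equation}
\label{eq:neighbour}
f(ye)=\varphi\left(\ma(y)\sm{\varpi}{e}{0}{1}\right),
\end{equation}
and this depends only on the residue of $e$ in $\Fq^{\times}$. We set
$$f^{0}(y):=\frac{1}{q-1}\sum_{e\in\Fq^{\times}}f(ye),\qquad U:=f-f^{0},\qquad I(t_{1},t_{2}):=\int_{C^{1}}U_{1}(\iota(t_{1})y)\overline{U_{2}(\iota(t_{2})y)}\,dy.$$

At the place $\p$ we have $\mm^{-1}\mw\mm=\sm{-1}{0}{\varpi}{1}\in G(\mc{O}_{\p})$. Hence
$$f(y)=\varphi(\mw\ma(y)\mm)=\omega(y)\varphi(\ma(1/y)\mw\mm)=\omega(y)\varphi(\ma(1/y)\mm\mw).$$
Since $\omega$ is unramified at $\p$, it follows that
\begin{equation}
\label{eq:reflection}
U_{i}(y)=\omega(y)U_{i}^{*}(1/y),\qquad I(t_{1},t_{2})=\omega(\iota(t_{1}/t_{2}))\,I^{*}(1/t_{1},1/t_{2}).
\end{equation}

Let $\psi_{q}(x):=\psi_{\p}(x/\varpi)$, a non-trivial character of $\Fq$, and let $z:=\varpi y$. By (F4) and (\ref{eq:neighbour}),
$$f(ye)=\varphi_{N}(\ma(z))+\alpha_{z}(0)+S_{z}(e),\qquad\text{where }S_{z}(e):=\sum_{x\in\Fq^{\times}}\alpha_{z}(x)\psi_{q}(xe).$$
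The function $S_{z}$ has sum zero on $\Fq$, so
\begin{equation}
\label{eq:U}
U(ye)=S_{z}(e)+\frac{S_{z}(0)}{q-1}.
\end{equation}
Put $z_{i}:=\varpi\iota(t_{i})y$ for $y\in C^{1}$, and $M_{i}:=q/t_{i}$, so that $|z_{i}|=1/M_{i}$. We replace $y$ by $ye$ in the definition of $I$ and average over $e$. Parseval's identity on $\Fq$ then gives
\begin{equation}
\label{eq:I}
I(t_{1},t_{2})=\frac{q}{q-1}\int_{C^{1}}\Bigg(\sum_{x\in\Fq^{\times}}\alpha_{1,z_{1}}(x)\overline{\alpha_{2,z_{2}}(x)}-\frac{S_{1,z_{1}}(0)\overline{S_{2,z_{2}}(0)}}{q-1}\Bigg)dy.
\end{equation}
By Lemma \ref{lem:means} $i)$, the second term contributes
\begin{equation}
\label{eq:zeroterm}
\ll(M_{1}M_{2})^{\sigma}(t_{1}t_{2})^{-1/2}.
\end{equation}

Formula (\ref{eq:I}) holds equally with the same form in both positions. Together with Lemma \ref{lem:means} $ii)$ for $t\geq1$, and with (\ref{eq:reflection}) for $t\leq1$, it yields
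\begin{equation}
\label{eq:L2}
\|U(\iota(t)\,\cdot)\|_{L^{2}(C^{1})}\ll(q/t^{\sharp})^{\sigma}\qquad\text{for all }t>0\text{ and every }\sigma>0.
\end{equation}

\begin{lem}
\label{lem:period}
We have
$$\mc{M}(\p)=q\int_{0}^{\infty}\!\!\int_{0}^{\infty}I(t_{1},t_{2})\,\frac{dt_{1}}{t_{1}}\frac{dt_{2}}{t_{2}}+O(q^{\varepsilon}).$$
\end{lem}

\begin{proof}
For a Hecke character $\chi$, the integral $\int_{F^{\times}\backslash\A^{\times}}U_{i}(y)\chi(y)|y|^{s}\,d^{\times}y$ is entire in $s$, by (\ref{eq:L2}). The function $U_{i}$ is invariant under $1+\p\mc{O}_{\p}$ and under $\mc{O}_{v}^{\times}$ for finite $v\neq\p$, and it has mean zero along $\mc{O}_{\p}^{\times}$. Thus the integral vanishes unless $\chi\in\mc{X}(\p)$.

If $\chi\in\mc{X}(\p)$ and $\Re s$ is large, we may replace $U_{i}(y)$ by $S_{i,\varpi y}(1)$, because their difference is $\mc{O}_{\p}^{\times}$-invariant. Unfolding and using (F3), we see that the integral equals
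$$\frac{\overline{\chi}(\varpi\partial)|\varpi\partial|^{-s}}{q-1}\Bigg(\sum_{x\in\Fq^{\times}}\chi_{\p}(x)\psi_{q}(x)\Bigg)L(1/2+s,\pi_{i}\otimes\chi)\,\hat{k}_{i}(\chi)\int_{0}^{\infty}\vartheta(t)t^{s}\,\frac{dt}{t}.$$
By analytic continuation this holds at $s=0$, where it gives the Fourier coefficients of the function $y\mapsto\int U_{i}(\iota(t)y)\,dt/t$ on $C^{1}$. The Gauss sum has modulus $q^{1/2}$. So, by Parseval's identity and (\ref{eq:k}), $\mc{M}(\p)$ is $(q-1)^{2}/q$ times the double integral in the statement. That integral is $O(q^{\varepsilon})$ by (\ref{eq:L2}).
\end{proof}

\subsection{Proof}

Let $q^{1/1000}\leq Y\leq q^{1/100}$. The next three lemmas treat the three ranges described in the Introduction. They are proved in Sections \ref{sec:unbalanced}, \ref{sec:diagonal}, and \ref{sec:central}.

\begin{lem}
\label{lem:unbalanced}
There is an absolute constant $\delta_{1}>0$ such that $I(t_{1},t_{2})\ll q^{-\delta_{1}}$ whenever $t_{1}^{\sharp},t_{2}^{\sharp}\leq q^{2}$ and $(t_{1}/t_{2})^{\sharp}\geq q^{1/1000}$.
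\end{lem}

\begin{lem}
\label{lem:diagonal}
There are polynomials $P_{Y}^{\circ}$ of degree at most $d$, independent of $\p$, such that
$$\int_{r^{\sharp}\leq Y}\int_{t^{\sharp}\geq Y^{2}}I(t,rt)\,\frac{dt}{t}\frac{dr}{r}=P_{Y}^{\circ}(\log q)+O(q^{\varepsilon}/Y).$$
If $\pi_{1}$ and $\pi_{2}$ are of the same type and $Y$ is large, the coefficient of $X^{d}$ in $P_{Y}^{\circ}(X)$ is $2ck(1)/d!$.
\end{lem}

\begin{lem}
\label{lem:central}
There are polynomials $Q_{t,r}$ of degree less than $d$ (zero if $d=0$), independent of $\p$ and continuous in $(t,r)$, such that for $r^{\sharp}\leq Y$ and $t^{\sharp}\leq Y^{2}$ we have
$$I(t,rt)=Q_{t,r}(\log q)+O\left(q^{-1/4}Y^{11}\right).$$
\end{lem}

We substitute $(t_{1},t_{2})=(t,rt)$ in Lemma \ref{lem:period}, and consider first the region $r^{\sharp}\geq Y$. The part where some $t_{i}^{\sharp}$ exceeds $q^{2}$ contributes $O(1/q)$ to the double integral. This follows from (\ref{eq:L2}), with $\sigma=2$ for that variable and $\sigma=1$ for the other. The remaining part has measure $O((\log q)^{2})$, and Lemma \ref{lem:unbalanced} applies there. In the region $r^{\sharp}\leq Y$ we use Lemmas \ref{lem:diagonal} and \ref{lem:central}. Since $q^{-1/4}Y^{11}\leq q^{-1/8}$, Proposition \ref{prop:cutoff} follows, with
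$$P_{Y}:=P_{Y}^{\circ}+\int_{r^{\sharp}\leq Y}\int_{t^{\sharp}\leq Y^{2}}Q_{t,r}\,\frac{dt}{t}\frac{dr}{r},\qquad\delta_{0}:=\frac{1}{2}\min\left\{\delta_{1},\frac{1}{1000}\right\}.$$

\section{Proof of Lemma \ref{lem:unbalanced}}
\label{sec:unbalanced}

The estimates of this section are valid for any two of our four forms. We may thus assume that $R:=t_{1}/t_{2}\geq q^{1/1000}$. We distinguish three cases.

\emph{Case 1: $t_{2}\geq R^{-1/4}$.} Then $t_{1}\geq1$. We regard $\alpha_{i}:=\alpha_{i,z_{i}}(x)$ as a function of $(y,x)\in C^{1}\times\Fq^{\times}$, with counting measure on the second factor. By H\"older's inequality and Lemma \ref{lem:means},
$$\|\alpha_{1}\alpha_{2}\|_{1}\leq\|\alpha_{1}\|_{1}^{1/2}\|\alpha_{1}\|_{2}^{1/2}\|\alpha_{2}\|_{4}\ll q^{\varepsilon}M_{1}^{1/4}(1+1/t_{2})^{3/4}M_{2}^{-1/4}\ll q^{\varepsilon}R^{-1/16}.$$
Since $t_{1}t_{2}\geq R^{1/2}$, it follows from (\ref{eq:I}) and (\ref{eq:zeroterm}) that $I(t_{1},t_{2})\ll q^{\varepsilon}R^{-1/16}$.

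\emph{Case 2: $t_{1}\leq R^{1/4}$.} By (\ref{eq:reflection}), this is Case 1 for $I^{*}(1/t_{1},1/t_{2})$, with the indices exchanged.

\emph{Case 3: $t_{1}\geq R^{1/4}$ and $t_{2}\leq R^{-1/4}$.} Let $\eta:=1/4000$. The ideles $z:=\varpi\iota(t_{1})y$ and $z':=\varpi\iota(1/t_{2})y^{-1}$ have modules $1/M$ and $1/M'$, with $M,M'\leq q^{1-\eta}$. We apply (\ref{eq:reflection}) to $U_{2}$ alone, replace $y$ by $ye$, and average over $e$. By (\ref{eq:U}) and Lemma \ref{lem:means} $i)$,
\begin{equation}
\label{eq:case3}
|I(t_{1},t_{2})|\leq\frac{1}{q-1}\int_{C^{1}}\Bigg|\sum_{e\in\Fq^{\times}}S_{1,z}(e)\overline{S_{2,z'}^{*}(1/e)}\Bigg|\,dy+O(1/q).
\end{equation}
By Lemma \ref{lem:means} $ii)$, the mean of $\|S_{1,z}\|_{\ell^{2}}^{2}$ over $y$ is $O(q^{1+\varepsilon})$, and this remains true if any of the terms $\xi$ are omitted. Taking $B$ large in that lemma, we also see that the part of $S_{1,z}$ coming from $\|\xi z_{\infty}\|^{n}>q^{\eta/2}$ has mean square norm $O(q^{-2})$. The same holds for $S_{2,z'}^{*}$. We discard these two parts, at a cost of $O(1/q)$ in (\ref{eq:case3}).

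Fix a compact set $\Omega\subset\A^{1}$ with $F^{\times}\Omega=\A^{1}$, and write $z=\gamma\iota(1/M)y_{0}$ with $\gamma\in F^{\times}$ and $y_{0}\in\Omega$. There is a fixed integer $D'\geq1$ such that $x:=D'\gamma\xi\in\mc{O}$ for all $\xi\in\Lambda(z)$. For the terms that we have kept,
$$\|x\|^{n}\ll Mq^{\eta/2}\leq q^{1-\eta/2}.$$
As $q$ is large, $D'$ and $y_{0,\p}$ are units at $\p$. So $[\xi z]=c_{1}x$ in $\Fq$, where $c_{1}\neq0$ does not depend on $\xi$. The same argument applies to $z'$. Hence, for each $y$, the two truncated functions satisfy the hypotheses of Proposition \ref{prop:bilinear}, with $\eta/3$ in place of $\eta$. That proposition and the Cauchy--Schwarz inequality in $y$ give
$$I(t_{1},t_{2})\ll q^{\varepsilon-\delta(\eta/3)}+1/q.$$
The exponents in all three cases are absolute, and the lemma follows.

\section{Proof of Lemma \ref{lem:diagonal}}
\label{sec:diagonal}

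We first show that, if $t_{0}:=\min\{t_{1},t_{2}\}\geq1$, then
\begin{equation}
\label{eq:diag}
I(t_{1},t_{2})=\int_{C^{1}}\sum_{\xi}W_{1}(\xi z_{1})\overline{W_{2}(\xi z_{2})}\,dy+O\left((M_{1}M_{2})^{\sigma}\left(t_{0}^{-1}+q^{-1/2}\right)\right).
\end{equation}
The ideles $z_{1}$ and $z_{2}$ have the same finite part. The first term in (\ref{eq:I}) is a sum over pairs $\xi_{1},\xi_{2}$ with $[\xi_{1}z_{1}]=[\xi_{2}z_{2}]\neq0$. Suppose that $\xi_{1}\neq\xi_{2}$ and, say, $t_{1}\leq t_{2}$. By (\ref{eq:minimum}),
$$t_{0}\ll\|(\xi_{1}-\xi_{2})z_{1,\infty}\|^{n}\leq\langle\xi_{1}z_{1}\rangle^{n}\langle\xi_{2}z_{2}\rangle^{n}.$$
So these pairs contribute $O((M_{1}M_{2})^{\sigma}/t_{0})$, by Lemma \ref{lem:means} $ii)$ with $j=2$ and $B=n$. To the pairs with $\xi_{1}=\xi_{2}$ we add those of residue zero, using Lemma \ref{lem:means} $iii)$. Replacing $q/(q-1)$ by $1$ and recalling (\ref{eq:zeroterm}), we obtain (\ref{eq:diag}).

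Now let $r^{\sharp}\leq Y$ and $X:=q/Y^{2}$. We integrate (\ref{eq:diag}), with $\sigma$ small, and unfold the sum. This gives
\begin{equation}
\label{eq:diagint}
\int_{Y^{2}}^{\infty}I(t,rt)\,\frac{dt}{t}=\int_{\substack{z\in\A^{\times}\\|z|\geq1/X}}W_{1}(z)\overline{W_{2}(\iota(r)z)}\,d^{\times}z+O(q^{\varepsilon}/Y).
\end{equation}
For $\Re s>0$ we define
$$Z_{r}(s):=\int_{\A^{\times}}W_{1}(z)\overline{W_{2}(\iota(r)z)}|z|^{s}\,d^{\times}z=Z_{r,\infty}(s)\prod_{\substack{v\in\mc{S}\\v\nmid\infty}}Z_{v}(s)\cdot\frac{L^{\mc{S}}(1+s,\pi_{1}\times\tilde{\pi}_{2})}{\zeta_{F}^{\mc{S}}(2+2s)},$$
where $Z_{r,\infty}$ and $Z_{v}$ are the corresponding local integrals. By (F1), these converge for $\Re s>-3/4$. Repeated integration by parts along $\iota(\mb{R}_{>0})$, together with (F1), gives $Z_{r,\infty}(s)\ll Y(1+|s|)^{-B}$ for $-1/4\leq\Re s\leq1$ and every $B$.

By Perron's formula, the integral on the right of (\ref{eq:diagint}) is $\frac{1}{2\pi i}\int_{(1)}Z_{r}(s)X^{s}\,ds/s$. Using (F2), we move the contour to $\Re s=-1/4$, and get
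$$\operatorname*{Res}_{s=0}\frac{Z_{r}(s)X^{s}}{s}+O\left(YX^{-1/4}\right).$$
The error is $O(1/Y)$. The residue is a polynomial of degree at most $d$ in $\log q$, whose coefficients do not depend on $\p$. Its coefficient of degree $d$ is $\lim_{s\to0}s^{d}Z_{r}(s)/d!$.

The same argument applies to $I^{*}$. By (\ref{eq:reflection}), the range $t\leq Y^{-2}$ thus gives a second such polynomial, whose coefficient of degree $d$ is $\overline{\omega}(\iota(r))\lim_{s\to0}s^{d}Z_{1/r}^{*}(s)/d!$. Integrating the sum of the two over $r^{\sharp}\leq Y$, we obtain $P_{Y}^{\circ}$.

Finally, suppose that $\pi_{1}$ and $\pi_{2}$ are of the same type. At a finite place where both are unramified, $W_{i,v}^{*}=W_{i,v}$. At the other finite places, the invariance of the pairing in (F3) gives $Z_{v}^{*}(0)=Z_{v}(0)$. Since $\mw\ma(\iota(1/r))\mw=\iota(1/r)\ma(\iota(r))$, the same invariance gives $Z_{1/r,\infty}^{*}(0)=\omega(\iota(r))Z_{r,\infty}(0)$. So the two coefficients of degree $d$ agree. By (F3), $Z_{r}(s)=Z_{r,\infty}(s)|\partial|^{-s}\mc{D}(1+s)$, and hence their common value is $cZ_{r,\infty}(0)/d!$. The function $r\mapsto Z_{r,\infty}(0)$ has compact support, and
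$$\int_{0}^{\infty}Z_{r,\infty}(0)\,\frac{dr}{r}=\int_{F_{\infty}^{1}}k_{1}\overline{k_{2}}\,du=k(1).$$
This proves the lemma.

\section{Proof of Lemma \ref{lem:central}}
\label{sec:central}

\subsection{Preliminaries}

For $b\in C^{\infty}(\mb{P}^{1}(F_{\infty}))$ we write $b(g):=b((0:1)g_{\infty})$, and we set
$$E(g,s;b):=\sum_{\gamma\in \mathrm{B}(F)\backslash G(F)}b(\gamma g)H(\gamma g)^{s}\qquad(\Re s>1).$$
We need the continuation of this series with a bound that is uniform in $b$ and $g$. This is provided by Godement's classical theta function argument.

\begin{lem}
\label{lem:Eisenstein}
The function $(s-1)E(g,s;b)$ extends holomorphically to $\Re s>1/2$. For $3/4\leq\Re s\leq2$ and $|s-1|\geq1/4$, we have
$$E(g,s;b)\ll\|b\|_{C^{5n}}(1+|s|)^{5n}\Ht(g)^{5/2}.$$
\end{lem}

\begin{proof}
Multiplying $g$ by a central element, we may assume that $|\det g|=1$. Fix a smooth, compactly supported function $\varrho$ on $\prod_{v\mid\infty}(F_{v}^{2}\setminus\{0\})$, radial in each factor, such that $\int_{F_{\infty}^{\times}}\varrho(yx)\,d^{\times}y=1$ for all $x$. For $x\in\A^{2}$, let
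$$\Xi_{s}(x):=\varrho(x_{\infty})b(x_{\infty})\prod_{v\mid\infty}\|x_{v}\|_{v}^{-2s}$$
if $x_{f}$ is integral, and $\Xi_{s}(x):=0$ otherwise. Write $\theta(\Xi,g):=\sum_{\xi\in F^{2}\setminus\{0\}}\Xi(\xi g)$. Unfolding, and then applying Poisson summation where $|y|\leq1$, we get
\begin{align*}
\zeta_{F}(2s)E(g,s;b)&=\int_{F^{\times}\backslash\A^{\times}}\theta(\Xi_{s},yg)|y|^{2s}\,d^{\times}y\\
&=\int_{|y|\geq1}\left(\theta(\Xi_{s},yg)|y|^{2s}+\theta(\widehat{\Xi}_{s},y\,{}^{t}g^{-1})|y|^{2-2s}\right)d^{\times}y+\frac{\widehat{\Xi}_{s}(0)}{2s-2}.
\end{align*}
Both $\Xi_{s}$ and $\widehat{\Xi}_{s}$ vanish unless $x_{f}$ lies in a fixed compact open subgroup. For bounded $\Re s$, both are $O(\|b\|_{C^{5n}}(1+|s|)^{5n}|x_{\infty}|_{2}^{-5n})$, where $|\cdot|_{2}$ is the Euclidean norm on $F_{\infty}^{2}\cong\mb{R}^{2n}$. The vectors $x=y\xi g$ with $x_{f}$ in this subgroup project to a lattice in $F_{\infty}^{2}$, and for $\xi\neq0$ they satisfy
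$$|x_{\infty}|_{2}^{n}\gg\|x\|_{\A}\geq|y|\Ht(g)^{-1/2}.$$
The same holds for ${}^{t}g^{-1}$, since $\Ht({}^{t}g^{-1})=\Ht(g)$. Hence both theta series are
$$\ll\|b\|_{C^{5n}}(1+|s|)^{5n}\Ht(g)^{5/2}|y|^{-5}.$$
The last integral therefore converges for $1/2<\Re s<5/2$, and the lemma follows.
\end{proof}

Fix a basis of the Lie algebra of $G(F_{\infty})$. By a derivative of order $j$ we mean a product of at most $j$ basis elements, acting on the right. Put $\ma_{r}:=\ma(\iota(r))$. The adjoint action of $\ma_{r}$ has eigenvalues $1$ and $r^{\pm1/n}$, so we have the following rule.
\begin{itemize}
\item[$(\ast)$] A derivative of order $j$ of the right translate of a function by $\ma_{r}$ is a linear combination of right translates of its derivatives of order $j$, with coefficients $O((r^{\sharp})^{j/n})$.
\end{itemize}

\subsection{Proof}

On functions $\phi$ that are right invariant under $G(\mc{O}_{\p})$, consider the Hecke operator
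$$T\phi(g):=\sum_{e\in\Fq}\phi\left(g\sm{\varpi}{e}{0}{1}\right)+\phi\left(g\sm{1}{0}{0}{\varpi}\right).$$
As in (\ref{eq:neighbour}), we have
\begin{equation}
\label{eq:Hecke}
\sum_{e\in\Fq^{\times}}\phi(\ma(ye)\mm)=T\phi(\ma(y))-\phi(\ma(\varpi y))-\phi(\varpi\,\ma(y/\varpi)).
\end{equation}
Now $T\varphi_{i}=q^{1/2}\lambda_{i}(\p)\varphi_{i}$. So (F1), (F4), and (\ref{eq:Hecke}) give $f_{i}^{0}(y)\ll q^{-1/3}Y^{2}$ for $|y|^{\sharp}\leq Y^{3}$. The function
$$\Phi(g):=\varphi_{1}(g)\overline{\varphi_{2}(g\ma_{r})}$$
is invariant under the centre, and $\Phi(\ma(y)\mm)=f_{1}(y)\overline{f_{2}(\iota(r)y)}$. It follows that
\begin{equation}
\label{eq:central}
I(t,rt)=\mc{A}(\Phi)+O\left(q^{-2/3}Y^{4}\right),\qquad\text{where }\mc{A}(\phi):=\int_{C^{1}}\phi(\ma(\iota(t)y)\mm)\,dy.
\end{equation}
Note that $(q-1)\mc{A}(\phi)$ is the mean of (\ref{eq:Hecke}) over $|y|=t$.

Fix a smooth function $V$ that vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. We set
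$$N(g):=\varphi_{1,N}(g)\overline{\varphi_{2,N}(g\ma_{r})},\qquad\Theta(g):=\sum_{\gamma\in \mathrm{B}(F)\backslash G(F)}V(H(\gamma g))N(\gamma g),\qquad\Psi:=\Phi-\Theta.$$
By (\ref{eq:twocusps}), the sum has at most one non-zero term. Moreover, $\Theta=0$ unless $d=4$. We treat $\Psi$ and $\Theta$ separately.

\emph{The contribution of $\Psi$.} We claim that all derivatives of $\Psi$ of order $2n$ are $O(Y^{5})$. It is enough to consider points with $H(g)=\Ht(g)=:h$. Then $h/Y\leq H(g\ma_{r})\leq\Ht(g\ma_{r})\leq hY$. If $h\leq2Y$, (F4) shows that $\Phi(g)$ and $\Theta(g)$ are $O(Y^{3})$. If $h>2Y$, then
$$\Psi(g)=(\varphi_{1}-\varphi_{1,N})(g)\overline{\varphi_{2}(g\ma_{r})}+\varphi_{1,N}(g)\overline{(\varphi_{2}-\varphi_{2,N})(g\ma_{r})}\ll Y.$$
The bounds in (F4) also hold for derivatives of $\varphi_{i}$, and the derivatives of $V\circ H$ are bounded. By $(\ast)$, differentiation therefore costs a factor $O(Y^{2})$, and the claim follows.

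In $L^{2}(\PGL_{2}(F)\backslash\PGL_{2}(\A))$ we decompose
$$\Psi=\sum_{\nu}\Psi_{\nu}\cdot\nu\circ\det+\Psi^{\perp}.$$
Here $\nu$ runs over the finitely many unramified Hecke characters with $\nu^{2}=1$, the $\Psi_{\nu}\ll Y^{5}$ are constants, and $\Psi^{\perp}$ is orthogonal to all one-dimensional representations. The orthogonal complement of these representations consists of the cuspidal spectrum and the continuous spectrum, which is tempered. By (F1), $T$ has norm at most $2q^{1/2+7/64}\ll q^{2/3}$ there. It commutes with derivatives, so all derivatives of $T\Psi^{\perp}$ of order $2n$ have $L^{2}$-norm $O(q^{2/3}Y^{5})$.

Let $|y|=t$. Modulo $F^{\times}$, we have $y=y_{0}\iota(t)$ with $y_{0}$ in the compact set $\Omega$. The group $\PGL_{2}(F_{\infty})$ has dimension $3n<2\cdot2n$, and our functions have fixed level. So we may apply Sobolev's inequality, at the point $\ma(y_{0})$, to the right translate of $T\Psi^{\perp}$ by $\ma_{t}$. With $(\ast)$, this gives $T\Psi^{\perp}(\ma(y))\ll q^{2/3}Y^{9}$. The functions $\nu\circ\det$ are eigenfunctions of $T$, and for $\nu\neq1$ the mean of $\nu$ over $|y|=t$ is zero. By (\ref{eq:Hecke}), we conclude that
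\begin{equation}
\label{eq:Psi}
\mc{A}(\Psi)=\Psi_{1}+O\left(q^{-1/3}Y^{9}\right).
\end{equation}
The constant $\Psi_{1}$ is the mean value of $\Psi$, and it does not depend on $\p$. If $d=0$, then $\Psi=\Phi$ and $\Psi_{1}=0$, because a cuspidal representation is orthogonal to all other cuspidal representations and to Eisenstein series. This proves the lemma for $d\leq1$.

\emph{The contribution of $\Theta$.} Let $d=4$. We apply (F4) to $\varphi_{1}$ and to the right translate of $\varphi_{2}$ by $\ma_{r}$, and find that
$$N(g)=H(g)\sum_{j=0}^{2}b_{j}(g)(\log H(g))^{j},\qquad b_{j}\in C^{\infty}(\mb{P}^{1}(F_{\infty})).$$
On the standard maximal compact subgroup of $G(F_{\infty})$, the $b_{j}$ are fixed linear combinations of the functions $g\mapsto N(\ma_{l}g)$ with $l=1,2,3$. Hence $\|b_{j}\|_{C^{5n}}\ll Y^{6}$, by (F4) and $(\ast)$.

For $\Re s>1$, let $V_{j}(s):=\int_{0}^{\infty}V(h)(\log h)^{j}h^{-s}\,dh$. Then
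$$V_{j}(s)=\left(-\frac{d}{ds}\right)^{j}\left(\frac{1}{s-1}\int_{1}^{2}V'(h)h^{1-s}\,dh\right).$$
So $V_{j}$ is meromorphic, with a single pole of order $j+1$ at $s=1$, and it decays rapidly in vertical strips. The operator $T$ acts on $E(\cdot,s;b)$ by the scalar $q^{s}+q^{1-s}$. By Mellin inversion,
$$T\Theta(g)=\sum_{j=0}^{2}\frac{1}{2\pi i}\int_{(2)}V_{j}(s)\left(q^{s}+q^{1-s}\right)E(g,s;b_{j})\,ds.$$
We take $g=\ma(y)$ with $|y|=t$, so that $\Ht(g)\leq Y^{2}$. In the term with $q^{s}$ we move the contour to $\Re s=3/4$. Lemma \ref{lem:Eisenstein} yields
$$T\Theta(\ma(y))=q\sum_{j=0}^{2}\operatorname*{Res}_{s=1}V_{j}(s)E(\ma(y),s;b_{j})q^{s-1}+O\left(q^{3/4}Y^{11}\right).$$
The sum of the residues is a polynomial of degree at most $3$ in $\log q$. Its coefficients are independent of $\p$, and they are $O(Y^{11})$ by Cauchy's formula on $|s-1|=1/4$.

Since $qt\geq2$ and $q/t\geq2$, the other two terms in (\ref{eq:Hecke}) are
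$$\Theta(\ma(y/\varpi))=qt\sum_{j=0}^{2}b_{j}(1)(\log qt)^{j},\qquad\Theta(\ma(\varpi y))=\frac{q}{t}\sum_{j=0}^{2}b_{j}(\mw)\left(\log\frac{q}{t}\right)^{j}.$$
We average over $y$ and divide by $q-1$. This shows that $\mc{A}(\Theta)$ is a polynomial of degree at most $3$ in $\log q$, with coefficients independent of $\p$ and continuous in $(t,r)$, up to an error $O(q^{-1/4}Y^{11})$. Together with (\ref{eq:central}) and (\ref{eq:Psi}), this completes the proof.

\section{Proof of Proposition \ref{prop:bilinear}}

\subsection{Preliminaries}

We may assume that $q$ is large. Then the characteristic $p\geq q^{1/n}$ of $\Fq$ is at least $7$. Let $\Gamma:=\PSL_{2}(\Fq)$. We use three known results.

\begin{itemize}
\item[(G1)] (Weighted Balog--Szemer\'edi--Gowers Theorem \cite[Lemma 1.4.1]{Tao}.) Let $\mu$ be a symmetric probability measure on a finite group, and let $L\geq2$. If $\|\mu*\mu\|_{\ell^{2}}>\|\mu\|_{\ell^{2}}/L$, there are a symmetric set $A$ and an element $g$ such that
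$$\#(A^{3})\ll L^{C}\#A,\qquad\#A\ll L^{C}\|\mu\|_{\ell^{2}}^{-2},\qquad\mu(gA)\gg L^{-C}.$$
The exponent $C$ and the implied constants are absolute.\vspace{1mm}

\item[(G2)] (Product Theorem \cite{PS}; see also \cite{Helfgott} and \cite{BGT}.) If $A$ generates $\Gamma$, then either $A^{3}=\Gamma$ or $\#(A^{3})\gg(\#A)^{1+\varepsilon_{0}}$, where $\varepsilon_{0}>0$ is absolute.\vspace{1mm}

\item[(G3)] (Dickson; see \cite{Faber}.) Let $p\geq7$. A finite subgroup of $\PGL_{2}(\overline{\mb{F}}_{p})$ of order divisible by $p$ either fixes a point of $\mb{P}^{1}(\overline{\mb{F}}_{p})$, or is conjugate to $\PSL_{2}(E)$ or $\PGL_{2}(E)$ for a finite subfield $E$.
\end{itemize}

The following lemma is the Bourgain--Gamburd argument \cite{BG}, in the form that we need.

\begin{lem}
\label{lem:BG}
For every $\gamma>0$ there is $\delta'>0$, depending only on $\gamma$, with the following property. Let $\mu$ be a probability measure on $\Gamma$ such that $\mu(gK)\leq q^{-\gamma}$ for all $g\in\Gamma$ and all proper subgroups $K$. Then $\|\rho(\mu)\|\ll q^{-\delta'}$ for every unitary representation $\rho$ of $\Gamma$ without non-zero invariant vectors.
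\end{lem}

\begin{proof}
Let $\check{\mu}(g):=\mu(g^{-1})$, $\mu_{0}:=\check{\mu}*\mu$, and $\mu_{j+1}:=\mu_{j}*\mu_{j}$. Each $\mu_{j}$ is symmetric. It is an average of left translates of $\mu$, so it satisfies the same hypothesis as $\mu$.

Let $\tau>0$ be small in terms of $\gamma$. Suppose that $\|\mu_{j}\|_{\ell^{2}}^{2}\geq q^{-5/2}$ and $\|\mu_{j+1}\|_{\ell^{2}}>q^{-\tau}\|\mu_{j}\|_{\ell^{2}}$, and let $A$ be given by (G1) with $L=q^{\tau}$. Since $\mu_{j}(gA)\gg q^{-C\tau}$, the set $A$ generates $\Gamma$ and $\#A\gg q^{\gamma-C\tau}$. Also, $\#(A^{3})\ll q^{5/2+2C\tau}$, so $A^{3}\neq\Gamma$. Then (G2) gives $q^{\varepsilon_{0}(\gamma-C\tau)}\ll q^{C\tau}$, which is false for small $\tau$ and large $q$.

Hence $\|\mu_{j}\|_{\ell^{2}}^{2}<q^{-5/2}$ for some $j\leq2/\tau$. We may assume that $\rho$ is irreducible, so that $\dim\rho\geq(q-1)/2$ by Frobenius' bound. By Plancherel's formula,
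$$\|\rho(\mu)\|^{2^{j+2}}=\|\rho(\mu_{j})\|^{2}\leq\frac{\#\Gamma}{\dim\rho}\|\mu_{j}\|_{\ell^{2}}^{2}\ll q^{-1/2}.$$
The lemma follows.
\end{proof}

Decreasing $\eta$ enlarges $\mc{B}$, so we may assume that $\eta\leq1/4$. Let
$$\mc{H}:=\left\{h\in\mc{O}:\|h\|^{n}\leq q^{\eta/2}\right\}.$$
Then $\#\mc{H}\asymp q^{\eta/2}$. Every non-zero $x\in\p$ satisfies $\|x\|^{n}\geq q$, so $\mc{H}$ injects into $\Fq$.

\begin{lem}
\label{lem:subfield}
Let $E$ be a proper subfield of $\Fq$, and let $a,b\in\Fq$. Then the number of $h\in\mc{H}$ with residue in $a+bE$ is $O(q^{3\eta/8})$.
\end{lem}

\begin{proof}
Fix one such element $h_{0}$, if there is any, and let $\mc{T}$ be the set of non-zero differences $h-h_{0}$. The elements of $\mc{T}$ have residues in $bE$. Choose an integer $l$ with $3/4\leq l\eta/2\leq7/8$. A product $x$ of $l$ elements of $\mc{T}$ satisfies $\|x\|^{n}\ll q^{7/8}$, so distinct products have distinct residues. These residues lie in $b^{l}E$. Hence there are at most $q^{1/2}$ distinct products.

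The ideal $x\mc{O}$ has $O(q^{\varepsilon})$ factorisations into $l$ ideals. By the Unit Theorem, a non-zero principal ideal has $O((\log q)^{n})$ generators $x'$ with $\|x'\|\leq q$. So each product arises from $O(q^{1/16})$ tuples in $\mc{T}^{l}$. It follows that $(\#\mc{T})^{l}\ll q^{9/16}$. Since $9/(16l)\leq3\eta/8$, the lemma is proved.
\end{proof}

\subsection{Proof}

By Minkowski's Theorem, there is a non-zero $\beta\in\p^{-1}$ with $\|\beta\|\ll q^{-1/n}$. For large $q$, it is too short to lie in the inverse different. Hence $x\mapsto\exp(2\pi i\operatorname{Tr}(\beta x))$ is a non-trivial character of $\mc{O}/\p$, and it equals $x\mapsto\psi_{q}(c_{0}x)$ for some $c_{0}\in\Fq^{\times}$. Let $a_{i}:=c_{0}/c_{i}$, and define
$$A_{i}f(e):=\frac{1}{\#\mc{H}}\sum_{h\in\mc{H}}f(e+a_{i}h).$$
If $x\in\mc{O}$, $\|x\|^{n}\leq q^{1-\eta}$, and $h\in\mc{H}$, then $\operatorname{Tr}(\beta xh)\ll q^{-\eta/(2n)}$. So $A_{i}$ multiplies each character $e\mapsto\psi_{q}(c_{i}xe)$ with $x\in\mc{B}$ by a number $1+o(1)$. Consequently $f_{i}=A_{i}f_{i}'$, where $f_{i}'$ has sum zero and $\|f_{i}'\|_{\ell^{2}}\leq2\|f_{i}\|_{\ell^{2}}$.

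We extend these functions to $\mb{P}^{1}(\Fq)$ by the value $0$ at $\infty$. Let $\rho$ be the representation of $\Gamma$ on the functions of sum zero on $\mb{P}^{1}(\Fq)$, and let $Jf(e):=f(1/e)$. Since $\mc{H}=-\mc{H}$, the operator $A_{1}$ is self-adjoint. Therefore,
\begin{equation}
\label{eq:operator}
\sum_{e\in\Fq^{\times}}f_{1}(e)\overline{f_{2}(1/e)}=\langle A_{1}f_{1}',JA_{2}f_{2}'\rangle=\langle f_{1}',A_{1}(JA_{2}J)Jf_{2}'\rangle=\langle f_{1}',\rho(\mu)Jf_{2}'\rangle.
\end{equation}
Here $\mu$ is the distribution of $\mn(a_{1}h_{1})\mn^{-}(a_{2}h_{2})$, where $h_{1}$ and $h_{2}$ are independent and uniform in $\mc{H}$, and $\mn^{-}(x):=\sm{1}{0}{x}{1}$.

Let $K$ be a proper subgroup of $\Gamma$ and let $g\in\Gamma$. We claim that $\mu(gK)\ll q^{-\eta/8}$. There are two cases.

\emph{Case 1: $K$ fixes the point $0$.} If $\mn(a_{1}h_{1})\mn^{-}(a_{2}h_{2})\in gK$, then $a_{1}h_{1}=g\cdot0$. This determines $h_{1}$, so $\mu(gK)\leq1/\#\mc{H}$.

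\emph{Case 2: $K$ does not fix $0$.} For fixed $h_{1}$, the admissible values of $a_{2}h_{2}$ lie in one coset of the additive group $\mc{V}:=\{x\in\Fq:\mn^{-}(x)\in K\}$. If $\mc{V}=\{0\}$, then again $\mu(gK)\leq1/\#\mc{H}$. Otherwise, $K$ contains an element of order $p$ whose only fixed point is $0$, so $K$ has no fixed point at all. By (G3), $K$ is conjugate to $\PSL_{2}(E)$ or $\PGL_{2}(E)$. These groups act transitively on the fixed points of their elements of order $p$, so we may choose the conjugating element to fix $0$. It then rescales the parameter of $\mn^{-}$, whence $\mc{V}=bE$ for some $b\neq0$. As $\mc{V}\subset\Fq$, we have $E\subset\Fq$. As $\#K<\#\Gamma$, we have $E\neq\Fq$. Lemma \ref{lem:subfield} now gives $\mu(gK)\ll q^{3\eta/8}/\#\mc{H}\ll q^{-\eta/8}$.

This proves the claim. For large $q$, Lemma \ref{lem:BG} thus applies with $\gamma=\eta/9$, and the proposition follows from (\ref{eq:operator}).

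\section{Proof of Theorems \ref{thm:fourth} and \ref{thm:main}}
\label{sec:final}

Let $Y_{j}:=2^{2^{j}}$, so that $Y_{j+1}=Y_{j}^{2}$. For large $j$, the Prime Ideal Theorem provides five prime ideals with norms
$$q_{l}\in\left[Y_{j}^{300+l},2Y_{j}^{300+l}\right],\qquad l=0,\dotsc,4.$$
For each of them, Proposition \ref{prop:cutoff} applies both with $Y=Y_{j}$ and with $Y=Y_{j+1}$. Subtracting the two formulae, we get
$$\left(P_{Y_{j+1}}-P_{Y_{j}}\right)(\log q_{l})\ll Y_{j}^{-300\delta_{0}}.$$
The five points $\log q_{l}$ are $O(\log Y_{j})$ and at mutual distance at least $1$, and our polynomials have degree at most $4$. By Lagrange interpolation, all coefficients of $P_{Y_{j+1}}-P_{Y_{j}}$ are $O(Y_{j}^{-200\delta_{0}})$. Hence $P_{Y_{j}}$ converges to a polynomial $P$ of degree at most $d$, and the coefficients of $P-P_{Y_{j}}$ are $O(Y_{j}^{-200\delta_{0}})$.

Now let $\p$ be any prime ideal of large norm, and choose $j$ with $q^{1/200}\leq Y_{j}\leq q^{1/100}$. Proposition \ref{prop:cutoff} gives
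$$\mc{M}(\p)=qP(\log q)+O\left(q^{1-\delta_{0}}(\log q)^{4}\right).$$
For the finitely many remaining primes, $\mc{M}(\p)$ converges by the convexity bound and the rapid decay of $\hat{k}$, so they are absorbed by the implied constant. If $\pi_{1}$ and $\pi_{2}$ are of the same type, the coefficient $2ck(1)/d!$ passes to the limit. This proves Theorem \ref{thm:main}, with $\delta=\delta_{0}/2$.

Finally, let $\pi_{1}=\pi_{2}=1\boxplus1$. Then $L(s,\pi_{i}\otimes\chi)=L(s,\chi)^{2}$ and $\mc{D}(s)=\zeta_{F}(s)^{4}/\zeta_{F}(2s)$. Thus $d=4$ and $c=\kappa^{4}/\zeta_{F}(2)$, and Theorem \ref{thm:fourth} follows.

\end{document}
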